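# Every irreducible symmetric space of compact type is a rigid Einstein manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetric metric on every irreducible symmetric space of compact type is isolated in the moduli space of Einstein metrics. This completes the solution of a problem begun by Koiso in 1980. We also prove that $E_6/F_4$ is unstable for the Einstein–Hilbert action. Both results follow from a closed-form computation of the quartic term of the reduced action in every direction in which the cubic term is critical.

## 1. Introduction

An Einstein metric $g$ with $\operatorname{Ric}=\Lambda g$ is *rigid* if every Einstein metric sufficiently $C^\infty$-close to $g$ is isometric to a multiple of $g$. Let $\varepsilon(g)$ be the space of *infinitesimal Einstein deformations*, that is, the trace-free, divergence-free solutions of the linearised equation.

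An element $h\in\varepsilon(g)$ is *integrable to order $k$* if some curve $g_t=g+th+O(t^2)$ satisfies $\operatorname{Ric}(g_t)=\Lambda g_t+O(t^{k+1})$. After rescaling the curve, this is the usual fixed-volume definition. Let $\mathcal Q\subset\varepsilon(g)$ be the cone of elements integrable to order two.

### Known results

We use the following two results for a simply connected irreducible symmetric space $M=G/K$ of compact type.

**(I)** (Koiso [K1].) We have $\varepsilon(g)=0$ unless $M$ is one of
$$SU(r)/SO(r),\quad SU(r),\quad SU(2r)/Sp(r)\quad(r\ge3),\qquad E_6/F_4,\qquad \mathrm{Gr}_p(\mathbb C^{p+q})\quad(p,q\ge2).$$
In these cases $\varepsilon(g)\cong\mathfrak g$ as a $G$-module.

**(II)** If $\mathfrak g=\mathfrak{su}(m)$, then $\mathcal Q=\{X: X^2\text{ is scalar}\}$ (Nagy–Semmelmann [NS]; Hall–Schwahn–Semmelmann [HSS1, HSS2]). For $M=SU(r)$, the cone $\mathcal Q$ consists of the pairs of such matrices in $\mathfrak{su}(r)\oplus\mathfrak{su}(r)$ (Batat–Hall–Murphy–Waldron [BHMW]). For $E_6/F_4$, we have $\mathcal Q=\varepsilon(g)$ (Koiso [K2]).

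For matrices of odd size, $\mathcal Q=0$ and rigidity follows. Rigidity remained open for
$$SU(2n),\quad SU(2n)/SO(2n),\quad \mathrm{Gr}_p(\mathbb C^{2n}),\quad SU(2r)/Sp(r),\quad E_6/F_4, \tag{1}$$
where $n\ge2$, $2\le p\le 2n-2$ and $r\ge3$. The survey of Schwahn and Semmelmann [SS] lists third-order integrability and the stability of $E_6/F_4$ as open, and expects rigidity.

For $SU(2n)$, isolation among *left-invariant* Einstein metrics was known [DG]. Third-order obstructions have been computed for some Ricci soliton deformations [LZ, SZ]. Nagy [N] has studied the third-order Einstein equation at Kähler–Einstein metrics.

### New results

**Theorem A.** *Every irreducible symmetric space of compact type is rigid, and so is every manifold isometrically covered by one. None of its nonzero infinitesimal Einstein deformations is integrable to order three.*

**Theorem B.** *The space $E_6/F_4$ is unstable for the Einstein–Hilbert action. That is, arbitrarily near the symmetric metric there are metrics of the same volume and strictly larger constant scalar curvature.*

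The new cases of Theorem A are all the spaces in (1).

A related argument is Hall's proof that $G_2$ is dynamically unstable [H]. He resolves a degenerate critical point by evaluating a higher variation, Kröncke's cubic integral [Kr], by character theory. On the spaces (1) the cubic term does not decide rigidity, so we evaluate the quartic term. The new difficulty is that the quartic term involves the solution of the second-order Einstein equation. We solve that equation explicitly and evaluate the integrals using characters, Schur orthogonality and invariant theory.

## 2. Reduction to a quartic polynomial

Let $(M^N,g)$ be closed, with $\operatorname{Ric}=\Lambda g$, $\Lambda>0$ and $N\ge3$. Write $\mathbb E$ for the average over $(M,g)$, and $(a,b)=\mathbb E\langle a,b\rangle$. We identify symmetric tensors, quadratic forms and symmetric endomorphisms. The coefficient of $t^j$ is denoted by $[t^j]$. Put
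$$\Delta=\operatorname{tr}\nabla^2,\qquad L=\Delta_L-2\Lambda=-\Delta-2\mathring R,\qquad \bar k=k-\tfrac12(\operatorname{tr}k)g,$$
where $\mathring Rg=\operatorname{Ric}$. On functions, $L=-\Delta-2\Lambda$. The Lichnerowicz Laplacian $\Delta_L$ commutes with the trace, the divergence and their adjoints.

Define
$$S(\gamma)=\frac1{\operatorname{Vol}(g)}\int_M(\operatorname{scal}_\gamma-(N-2)\Lambda)\,dV_\gamma,\qquad \operatorname{Ein}(\gamma)=\operatorname{Ric}_\gamma-\Lambda\gamma.$$
The gradient of $S$ at $\gamma$ is $-\overline{\operatorname{Ein}(\gamma)}$, with the bar and the pairing taken with respect to $\gamma$. At $g$,
$$2\operatorname{Ein}'(k)=Lk+\mathcal L_{\operatorname{div}\bar k}\,g. \tag{2}$$

On $\ker\operatorname{div}$, the Hessian of $S$ is Fredholm with kernel $\varepsilon(g)$; see [B, Chapter 12]. The analytic implicit function theorem in Hölder spaces therefore gives an equivariant analytic map
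$$h\longmapsto\gamma(h)=g+h+O(|h|^2),\qquad h\in\varepsilon(g)\text{ small}.$$
It is characterised by two conditions: $\gamma(h)-g-h$ lies in $\ker\operatorname{div}\cap\,\varepsilon(g)^\perp$, and $dS_{\gamma(h)}$ vanishes on that space. Expand in homogeneous terms:
$$F(h)=S(\gamma(h))-S(g)=F_3(h)+F_4(h)+\cdots.$$
Every solution of $\operatorname{Ein}=0$ near $g$ in $g+\ker\operatorname{div}$ equals $\gamma(h)$ for a critical point $h$ of $F$.

By the Bianchi identity, $[t^2]\overline{\operatorname{Ein}(\gamma(th))}$ is divergence-free. Hence it equals $-\nabla F_3(h)\in\varepsilon(g)$. The image of the Hessian is orthogonal to $\varepsilon(g)$, so $\mathcal Q=\{\nabla F_3=0\}$. For $h\in\mathcal Q$, the curve $\gamma(th)$ is Einstein to second order.

**Lemma 1.** *Let $g_t$ be a curve through $g$ with tangent $h+\mathcal L_Vg$, where $h\in\varepsilon(g)$. Write $\operatorname{Ein}(g_t)=t^2\mathcal R+O(t^3)$. If $2\operatorname{Ein}'(y)=\mathcal R$, then $h\in\mathcal Q$ and*
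$$F_4(h)=[t^4]S(g_t)+(\bar{\mathcal R},y).$$

*Proof.* The curve $g_t-2t^2y$ is Einstein to second order. Pulling it back by the flow of $-V$ shows that $h\in\mathcal Q$. Since $dS_{g_t}=O(t^2)$,
$$S(g_t+t^2k+O(t^3))=S(g_t)+t^4q(k)+O(t^5),$$
where $q(k)=-(\bar{\mathcal R},k)-\frac12(\overline{\operatorname{Ein}'(k)},k)$.

The stationary points of $q$ are the $k$ for which $g_t+t^2k$ is Einstein to second order. Since $q$ is quadratic, they all have the same value, namely $q(-2y)=(\bar{\mathcal R},y)$. The pullback of $\gamma(th)$ by the flow of $V$ is one such corrected curve, and along it $[t^4]S=F_4(h)$. ∎

**Lemma 2.** *Suppose $F_4>0$ on $\mathcal Q\setminus\{0\}$.*

1. *The metric $g$ is an isolated solution of $\operatorname{Ein}=0$ in $g+\ker\operatorname{div}$.*
2. *No nonzero $h\in\varepsilon(g)$ is integrable to order three.*
3. *If $\mathcal Q\neq0$, then $g$ is unstable in the sense of Theorem B.*

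*Proof.* (1) Suppose $r_j\xi_j$ are critical points of $F$, with $r_j\downarrow0$, $|\xi_j|=1$ and $\xi_j\to\xi$. Then $\nabla F_3(\xi_j)=O(r_j)$, so $\xi\in\mathcal Q$ and $F_3(\xi)=0$. Near $\xi$, the Łojasiewicz gradient inequality gives $|F_3|^\theta\le C|\nabla F_3|$ for some $\theta\in(0,1)$. Hence $F_3(\xi_j)=o(r_j)$. The radial derivative of $F$ gives
$$0=3F_3(\xi_j)+4r_jF_4(\xi_j)+O(r_j^2).$$
Thus $F_4(\xi)=0$, a contradiction.

(2) If $\operatorname{Ein}(g_t)=O(t^4)$, then $S(g_t)=S(g)+O(t^5)$. Lemma 1 with $y=0$ gives $h\in\mathcal Q$ and $F_4(h)=0$.

(3) For $0\ne h\in\mathcal Q$, the scalar curvature of $\gamma(th)$ is $N\Lambda+O(t^3)$. As $\varepsilon(g)\neq0$, the manifold is not a round sphere. By Obata's theorem, $N\Lambda/(N-1)$ is therefore not an eigenvalue of $-\Delta$. The implicit function theorem gives a conformal factor $1+O(t^3)$ that makes the scalar curvature exactly $N\Lambda$. This changes $S$ by $O(t^5)$. The new metrics satisfy
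$$2\Lambda\operatorname{Vol}/\operatorname{Vol}(g)=S=2\Lambda+t^4F_4(h)+O(t^5).$$
For small $t\ne0$ their volume exceeds $\operatorname{Vol}(g)$. Rescale them to volume $\operatorname{Vol}(g)$. ∎

We shall use the following standard identity. If $C=\nabla^\gamma-\nabla^g$ and $dV_\gamma=e^fdV_g$, then
$$(\operatorname{Ric}_\gamma+\nabla_\gamma^2f)_{ij}=\Lambda g_{ij}+\nabla_kC^k_{ij}-C^k_{il}C^l_{jk}. \tag{3}$$

## 3. Deformations that are Killing tensors

**Proposition 3.** *Let $h\in\varepsilon(g)$ satisfy $\Delta h=-\Lambda h$ and $\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij}=0$. Put*
$$T=h^{kl}\nabla_k\nabla_lh,\quad U=\sum_k(\nabla_kh)^2,\quad W_{ij}=\langle\nabla_ih,\nabla_jh\rangle,\quad E=T+U-\tfrac12W.$$
*If $Ly-E$ is the Hessian of a function, then $h\in\mathcal Q$ and*
$$F_4(h)=I+(E,y),\qquad I:=\tfrac14(h^2,\ \Lambda h^2+2T-2W).$$

*Proof.* Take $\gamma=g+th$ and $H=|h|^2$. Then
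$$f=-\tfrac14t^2H+O(t^3),\qquad C^k_{ij}=-t\gamma^{kl}\nabla_lh_{ij}.$$
Squaring the Killing identity gives $W_{ij}=2U_{ij}+2\nabla_kh_{il}\nabla_lh_{jk}$. So (3) yields
$$\operatorname{Ein}(\gamma)+\nabla^2_\gamma f=t^2E+t^3E_3+O(t^4),$$
$$(E_3)_{ij}=-\nabla_k\big((h^2)^{kl}\nabla_lh_{ij}\big)+h^{ka}\big(\nabla_ah_{il}\nabla_lh_{jk}+\nabla_ah_{jl}\nabla_lh_{ik}\big).$$
We have $\operatorname{tr}E=\frac12|\nabla h|^2=-\frac14LH$. Hence
$$\mathcal R=E+\tfrac14\nabla^2H,\qquad \operatorname{tr}\mathcal R=\tfrac12(\Delta H+\Lambda H).$$
The Bianchi identity $\operatorname{div}\bar{\mathcal R}=0$ now says that $\operatorname{div}E=0$.

*The action.* Let $\mathcal W(t)=\mathbb E[\operatorname{scal}_\gamma+|df|_\gamma^2+2\Lambda f]$. The measure $e^{-f}dV_\gamma$ is fixed, so Perelman's variation formula [P, §1] gives
$$\mathcal W'=-\mathbb E\langle\operatorname{Ein}(\gamma)+\nabla_\gamma^2f,h\rangle_\gamma.$$
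Thus $4[t^4]\mathcal W=2(E,h^2)-(E_3,h)$. Put $J=\mathbb E\sum_l\operatorname{tr}(h\,\nabla_lh\,h\,\nabla_lh)$. Integration by parts and the Killing identity give
$$(E_3,h)=(h^2,W)-J,\qquad \Lambda(h^2,h^2)=(\nabla(h^3),\nabla h)=2(h^2,U)+J.$$
Therefore $[t^4]\mathcal W=I$. Up to a constant,
$$S-\mathcal W=\mathbb E\big[(\operatorname{scal}_\gamma-N\Lambda)(e^f-1)+2\Lambda(e^f-1-f)-|df|^2_\gamma\big].$$
It follows that $[t^4]S=I-\frac1{16}\mathbb E[\Lambda H^2-|dH|^2]$.

*The correction.* Replace $y$ by its divergence-free part. Then $Ly=E$, so $\psi=\operatorname{tr}y+H/4$ satisfies $L\psi=0$. The tensor $\Lambda\psi g+\nabla^2\psi$ is divergence-free, lies in $\ker L$, and has trace $(N-2)\Lambda\psi$. Subtracting a multiple of it, we arrange that $\operatorname{tr}y=-H/4$. Neither change affects $(E,y)$.

Now (2) gives $2\operatorname{Ein}'(y)=\mathcal R$, and
$$(\bar{\mathcal R},y)=(E,y)+\tfrac1{16}\mathbb E[\Lambda H^2-|dH|^2].$$
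Apply Lemma 1. ∎

## 4. The four Jordan families

Let $\mathcal J=\operatorname{Herm}_r(\mathbb K)$ with the product $x\circ v=\frac12(xv+vx)$. Here $\mathbb K=\mathbb R,\mathbb C,\mathbb H$, or $\mathbb K=\mathbb O$ and $r=3$. Let $\operatorname{Tr}$ be a positive multiple of the real trace, and put $m=\operatorname{Tr}1$.

We use the following standard description of $SU(r)/SO(r)$, $SU(r)$, $SU(2r)/Sp(r)$ and $E_6/F_4$; see [HSS2, §3].

- The tangent space is the traceless part $\mathcal J_0$, with $\langle x,v\rangle=\operatorname{Tr}(x\circ v)$.
- The isotropy algebra is $\operatorname{Der}\mathcal J$.
- The curvature is $R(v,x)x=4(x^2\circ v-x\circ(x\circ v))$.

For $x\in\mathcal J_0$, put $h_x(v,v)=\langle x,v^2\rangle$. By Schur's lemma, $|h_x|^2=\kappa|x|^2$ for a constant $\kappa$. Gasqui and Goldschmidt showed that $Z\mapsto h_Z$ is an isomorphism from Killing fields onto $\varepsilon(g)$; see [BHMW, §2] and [HSS2, §3].

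Fix a Killing field $Z$, and put $h=h_Z$, $D=\nabla Z$ and $\rho=|Z|^2$. Since $D$ is a derivation, $h$ is a Killing tensor. Since $\Delta Z=-\Lambda Z$, we have $\Delta h=-\Lambda h$. So Proposition 3 applies, and $Lh=0$ gives $\mathring Rh_x=\frac\Lambda2h_x$.

Define the quadratic forms
$$a=\rho g,\quad b(v)=\langle Z,v\rangle^2,\quad c(v)=\langle Z^2,v^2\rangle,\quad e(v)=2|Z\circ v|^2-c(v),\quad u(v)=|Dv|^2.$$
Put $c_0=c-a/m=h_{hZ}$, which is trace-free. In the associative cases $e(v)=\operatorname{Tr}(ZvZv)$.

Write $\equiv$ for equality modulo constant multiples of $\nabla^2\rho$. Using $\nabla^2_{v,v}Z=-R(Z,v)v$ and $\mathring Rb=2(c-e)$, we get
$$\begin{gathered}
h^2=\tfrac12(c+e)-b/m,\qquad T=-\tfrac\Lambda2c_0,\qquad W=\kappa u,\qquad \nabla^2\rho=2u-4(c-e),\\
Lb=2\Lambda b-2u-4(c-e)\equiv2\Lambda b-8(c-e).
\end{gathered}\tag{4}$$

### 4.1 The space $E_6/F_4$

Take $m=3$; here $N=26$. Polarising $\operatorname{Tr}x^4=\frac12|x|^4$ on $\mathcal J_0$ gives $4c+2e=a+2b$. Hence
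$$h^2=\tfrac16b-\tfrac12c_0+\tfrac1{12}a,\qquad c-e=3c_0+\tfrac12a-b,\qquad |hZ|^2=\tfrac16\rho^2. \tag{5}$$
Taking traces gives $\kappa=7/3$ and $\Lambda=24$.

The invariant squared norm on $\mathfrak e_6$ is $\rho$ plus a multiple of $|D|^2$. The averages of these two summands have ratio $26:52$, and $\mathbb E|D|^2=24\,\mathbb E\rho$. So the squared norm is $\rho+|D|^2/12$. Normalise it to be $3$. Then
$$\operatorname{tr}u=12(3-\rho),\qquad -\Delta\rho=72(\rho-1).$$

The basic invariants of $E_6$ have degrees $2,5,6,8,9,12$. Therefore polynomials of degree at most four have the same average over an adjoint orbit as over the sphere containing it. This gives
$$\mathbb E\rho=1,\qquad \mathbb E\rho^2=9\cdot\frac{26\cdot28}{78\cdot80}=\frac{21}{20}.$$

The module $S^2\mathfrak f_4=\mathbf1\oplus\mathbf{324}\oplus\mathbf{1053}$ does not contain $\mathcal J_0=\mathbf{26}$. So for an orthonormal basis $x_k$, the traceless part of $\sum_k(Dx_k)^2$ vanishes. Consequently $\langle c_0,u\rangle=0$ and $-\Delta(hZ)=48\,hZ$.

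The first identity of (5) is algebraic in $Z$. Applying it to each $Dx_k$ and summing gives $U=u/6+3g-a$. Thus
$$E=3g-a-12c_0-u\equiv3g-2a-18c_0+2b.$$
We also have
$$Lg=-48g,\quad La=24a-72g,\quad Lc_0=24c_0,\quad Lb\equiv56b-24c_0-4a.$$
Hence $Ly\equiv E$ for
$$y=\tfrac3{56}g-\tfrac{13}{168}a-\tfrac57c_0+\tfrac1{28}b.$$

The required pairings are
$$(c_0,b)=\tfrac7{40},\quad(c_0,c_0)=\tfrac{49}{120},\quad(a,u)=\tfrac{117}5,\quad(b,u)=\tfrac14\mathbb E|d\rho|^2=\tfrac9{10}.$$
They give
$$(E,g)=28,\quad(E,a)=\tfrac{273}{10},\quad(E,c_0)=-\tfrac{49}{10},\quad(E,b)=-\tfrac{21}{20},$$
$$(h^2,h^2)=\tfrac{77}{240},\quad(h^2,c_0)=-\tfrac7{40},\quad(h^2,u)=\tfrac{21}{10}.$$
So $I=21/40$ and $(E,y)=57/20$. Therefore
$$\boxed{F_4(h)=27/8>0.}\tag{6}$$

### 4.2 The second-order equation in the classical families

Let $d=\dim_{\mathbb R}\mathbb K$ and $\operatorname{Tr}=\sqrt d\operatorname{Re}\operatorname{tr}$, so that $m=r\sqrt d$. Put $\eta=1,0,-1$ for $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ respectively, and $\chi=1-\eta^2$.

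For an orthonormal basis $x_k$ of $\mathcal J$ and any matrix $Y$, a computation with matrix units gives
$$\sum_kx_kYx_k=\tfrac{\sqrt d}2(\operatorname{tr}Y)1+\tfrac\eta2Y^*. \tag{7}$$
For $\mathbb H$, the trace in (7) means its real part. Such "sandwich" identities are also the main tool of [HSS2]. From (7),
$$N=\tfrac12m(m+\eta)-1,\quad\operatorname{tr}c=\tfrac Nm\rho,\quad\operatorname{tr}e=\big(\tfrac\eta2-\tfrac1m\big)\rho,\quad\Lambda=m,\quad\kappa=\frac{m^2+2\eta m-8}{4m}.$$

Write $D=[A,\cdot\,]$ with $A$ skew-Hermitian, and traceless if $\mathbb K=\mathbb C$. At each point the Killing field is represented by $A+iZ\in\mathfrak{su}(m)$ for $\mathbb R,\mathbb H$, and by the pair $(A+iZ,A-iZ)$ for $\mathbb C$. By (II), a nonzero element of $\mathcal Q$ can be scaled so that, everywhere on $M$,
$$Z^2-A^2=1.$$
For $\mathbb R$ and $\mathbb H$ we also have $AZ+ZA=0$.

For $\mathbb C$, every element of $\mathcal Q$ is conjugate to $(sX_0,tX_0)$, where $X_0^2=-1$. The element $X_0$ is conjugate to $-X_0$, and inversion in $SU(r)$ exchanges the two factors. So $F_4(sX_0,tX_0)$ is a linear combination of $(s^2-t^2)^2$ and $s^2t^2$. It therefore suffices to prove positivity in two cases:

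- $s=t$, where $AZ+ZA=0$;
- $t=0$, where $A=iZ$.

Put $b'(v)=\langle iA,v\rangle^2$ for $\mathbb C$, and $b'=0$ otherwise. Expanding the commutators and using (7) and $-A^2=1-Z^2$, we obtain
$$\begin{aligned}
\sum_k(Dx_k)^2&=\tfrac{m+4\eta}2(1-Z^2)+\tfrac12(m-\rho),\\
\sum_k\operatorname{Tr}(v\,Dx_k\,v\,Dx_k)&=\big(-\tfrac\eta2u+2\eta(g-c)-b'\big)(v).
\end{aligned}\tag{8}$$
In particular $\operatorname{tr}u=(m+2\eta)(m-\rho)$. Since $U(v)=\sum_k|v\circ Dx_k|^2-u(v)/m$, equations (4) and (8) give
$$E=\tfrac{m+4\eta}2\,g+\tfrac14a-\tfrac{3m+8\eta}4\,c-\tfrac{m+4\eta}8\,u-\tfrac12b'. \tag{9}$$

We have $2\mathring Rc=mc+a$, and (7) gives $\mathring Re=\eta(c-e)-b$. The Leibniz rule and (8) then yield
$$\begin{aligned}
La&=2(m+2\eta)(a-mg),&Le&\equiv2me+4\eta(c-g)+2(b+b'),\\
Lc&=2(m+2\eta)(c-g),&Lb'&\equiv2mb'-8\chi(c-e).
\end{aligned}$$
For the last formula, apply the exact expression for $Lb$ in (4) to the Killing field $iA$, whose derivative is $[-iZ,\cdot\,]$.

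Put $\omega=g+e-c-(b+b')/m$. These formulas show that
$$L\omega\equiv\tfrac2m(m^2-4-4\chi)(e-c).$$
Hence $Ly\equiv E$ for
$$y=\frac{a-(3m+8\eta)c}{8(m+2\eta)}-\frac{b'}{4m}+\frac{m^2+4\eta m+8\chi}{8(m^2-4-4\chi)}\,\omega. \tag{10}$$
Indeed, $L$ maps the first summand to the first three terms of (9), and the other two summands supply the rest. The denominators are nonzero because $m\ge4$ whenever $\mathcal Q\ne0$.

### 4.3 The case $AZ+ZA=0$

Put $P_1=\mathbb E\rho$, $P_2=\mathbb E\rho^2$ and $P_4=\mathbb E\operatorname{Tr}Z^4$. From $DZ=2AZ$ and (8),
$$(b,u)=4(P_1-P_4),\qquad(e,u)=0,\qquad(c,u)=\tfrac{m+4\eta}2(P_1-P_4)+\tfrac12(mP_1-P_2).$$
The identity $\mathbb E\Delta\operatorname{Tr}Z^4=0$ gives $(c,u)=mP_4/2$.

Next, $-\Delta\rho=4(m+\eta)\rho-2m(m+2\eta)$ and $|d\rho|^2=4\langle b,u\rangle$. Integrate the first equation against $1$ and against $\rho$, and compare the two expressions for $(c,u)$. This gives
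$$P_1=\frac{m(m+2\eta)}{2(m+\eta)},\qquad 4(P_1-P_4)=(m+\eta)(P_2-P_1^2),\qquad P_2=2(m+2\eta)(P_1-P_4).$$
The solution is
$$P_1=4\big(m+3\eta-\tfrac{2\chi}m\big)\sigma,\quad P_2=2(m+2\eta)^2\sigma,\quad P_4=\big(3m+10\eta-\tfrac{8\chi}m\big)\sigma,$$
where
$$\sigma=\frac{m(m+2\eta)}{8(m+\eta)(m+3\eta-2\chi/m)}.$$

Pairings with $g$ and $a$ follow from the traces in §4.2. Directly, $(b,b)=P_2$ and $(b,c)=(b,e)=P_4$. For pairings among $c$ and $e$, take the trace over $\mathcal J$ using (7), then add $-2P_4/m+P_2/m^2$ to remove the identity direction:
$$(c,c)=\kappa P_4+\big(\tfrac14+\tfrac1{m^2}\big)P_2,\quad(c,e)=\big(\tfrac\eta2-\tfrac2m\big)P_4+\tfrac{P_2}{m^2},\quad(e,e)=(c,e)+\tfrac12P_2.$$
For $\mathbb C$ we also have $\operatorname{tr}b'=m-\rho$ and
$$(b',b')=P_2,\qquad(b',c)=-(b',e)=P_1-P_4,\qquad(b',b)=(b',u)=0.$$

Substitution gives the following values, each divided by $\kappa\sigma$.

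| | $\eta=\pm1$ | $\eta=0$ |
|---|---|---|
| $I$ | $(m+4\eta)^3/(16m)$ | $(m^2+32)/16$ |
| $(E,g)$ | $2m(m+3\eta)$ | $2(m^2-2)$ |
| $(E,a)$ | $m^3+4\eta m^2-8\eta$ | $m(m^2-4)$ |
| $(E,b)$ | $-m$ | $-m$ |
| $(E,b')$ | $0$ | $3m$ |
| $(E,c)$ | $(m^3+5\eta m^2+12m+16\eta)/(2m)$ | $(m^2+8)/2$ |
| $(E,e)$ | $(\eta m^2+12m+16\eta)/(2m)$ | $4$ |
| $(E,\omega)$ | $(3m^2+8\eta m+2)/2$ | $3(m^2-4)/2$ |

For $\eta=\pm1$, Proposition 3 and (10) give
$$\frac{F_4(h)}{\kappa\sigma}=-\frac{\eta m(m+4\eta)}{16(m+2\eta)}+\frac{m(m+4\eta)(3m^2+8\eta m+2)}{16(m^2-4)}.$$
Here $m\ge4$ for $\eta=1$, and $m\ge6$ for $\eta=-1$. Therefore
$$\boxed{F_4(h)=\frac{m(m+4\eta)^2(3m+4\eta)}{512(m+3\eta)}>0.}\tag{11}$$

For $\eta=0$ they give
$$\frac{F_4(h)}{\kappa\sigma}=-\frac34+\frac{3(m^2+8)(m^2-4)}{16(m^2-8)},\qquad\text{so}\qquad\boxed{F_4(h)=\frac{3m^5}{512(m^2-2)}>0.}\tag{12}$$

### 4.4 The case $\mathbb K=\mathbb C$, $A=iZ$

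Now $Z^2=\frac12$, so $c=g/2$, $a=mg/2$, $b'=b$ and $u=g-2e$. The tensor $\omega=2h^2$ is the projection onto the matrices that commute with $Z$ and are traceless on both of its eigenspaces. Its rank is $\ell=(m^2-8)/4$.

We have $T=0$ and $(\omega,u)=(\omega,b)=0$, and (9) becomes $E=m\omega/4$. Hence $I=m\ell/16$, and (10) gives
$$\boxed{F_4(h)=\frac{m\ell}{16}+\frac{m\ell}4\Big(\frac{m^2+8}{8(m^2-8)}-\frac18\Big)=\frac{m^3}{64}>0.}\tag{13}$$

## 5. The Grassmannians

Here we apply Lemma 1 to an explicit family of Hermitian metrics. The notation of §4 is no longer in force.

Let $p,q\ge2$, with $m=p+q$ even. Put
$$n=pq,\quad k=n-1,\quad\mu=m^2,\quad c=\frac{q-p}k,\quad x=1-c^2,\quad\beta=\tfrac12kc^2,\quad\Pi_\pm=n+1\pm m.$$
Then $\mu=4n+k^2c^2$ and $\Pi_+\Pi_-=k^2x$. Also $|c|<\frac12$, since $2|q-p|<pq-1$.

Identify the tangent space with $\mathbb C^{p\times q}$, with $\langle v,w\rangle=2\operatorname{Re}\operatorname{tr}(vw^*)$. Then $N=2n$ and $\Lambda=m$.

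Fix a Hermitian matrix $X$ with $X^2=1$ and $\operatorname{tr}X=0$. Relative to a $p$-plane and its orthogonal complement, write
$$X=\begin{pmatrix}A&B\\B^*&D\end{pmatrix}.$$
The blocks satisfy $A^2+BB^*=1$, $D^2+B^*B=1$ and
$$\nabla_vA=Bv^*+vB^*,\qquad\nabla_vB=vD-Av.$$
Put $\alpha=\operatorname{tr}A=-\operatorname{tr}D$ and $\tau=\operatorname{tr}BB^*$. Then $\nabla\alpha=B$ and $\Delta\alpha=-2m\alpha$. As tensors, $A$ and $D$ denote $v\mapsto Av$ and $v\mapsto vD$, so that $\nabla^2\alpha=D-A$. These tensors go back to Gasqui and Goldschmidt; see [HSS1].

Our family is
$$\Phi=\cosh t+(\sinh t)A,\qquad\lambda=\log\det\Phi,\qquad\gamma=\langle\Phi^{-1}\cdot,\cdot\rangle,\qquad g_t=e^{c\lambda}\gamma.$$
Its tangent is $c\alpha g-A$. Since $\operatorname{div}A=p\,d\alpha$, the tensor
$$h_X=c\alpha g-A+\tfrac{c-p}m\nabla^2\alpha$$
is trace-free and divergence-free. It is nonzero, because $D$ occurs in it with nonzero coefficient and $q\ge2$.

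We show in §5.1 that $\operatorname{Ein}(g_t)=O(t^2)$, so $h_X\in\varepsilon(g)$. The map $X\mapsto h_X$ extends linearly and equivariantly to all traceless Hermitian matrices. By (I) and (II), every element of $\mathcal Q$ is a multiple of some $h_X$ with $X^2=1$.

### 5.1 The Ricci tensor

Define the quadratic forms
$$a=\langle BB^*v,v\rangle,\qquad a'=\langle vB^*B,v\rangle,\qquad j=\langle AvD,v\rangle,$$
$$b=2|\operatorname{tr}Bv^*|^2,\qquad b'=2\operatorname{Re}(\operatorname{tr}Bv^*)^2,\qquad e=2\operatorname{Re}\operatorname{tr}(Bv^*Bv^*).$$
The traces of $a,a',b,b',e$ are $2q\tau,2p\tau,2\tau,0,0$. Also $d\alpha\otimes d\alpha=b+b'$.

For $\gamma$ we have $f=-q\lambda$, and the Koszul formula gives
$$C(v,v)=\sinh t\,\big(-Bv^*\Phi^{-1}v-vB^*\Phi^{-1}v+vv^*\Phi^{-1}B\big). \tag{14}$$
Thus $C=tC_1+t^2C_2+O(t^3)$, where
$$C_1=-Bv^*v-vB^*v+vv^*B,\qquad C_2=Bv^*Av+vB^*Av-vv^*AB.$$

The real trace of $w\mapsto YwY'$ is $2\operatorname{Re}(\operatorname{tr}Y\operatorname{tr}Y')$, and antilinear maps have trace zero. These two rules give the terms of (3):
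$$\begin{aligned}
\operatorname{div}C_1&=-qA-pD,\\
\operatorname{div}C_2&=pj+q(g-a)-\tau g+b+b',\\
\operatorname{tr}\big(C_1(v,\cdot)^2\big)&=\tfrac12(me+qa'-pa+b-\tau g)(v).
\end{aligned}\tag{15}$$
Modulo $t^3$ we also have
$$\begin{aligned}
\lambda&=t\alpha+\tfrac12t^2\tau,&\nabla^2_\gamma\lambda&=t(D-A)+t^2(g-2a-j),\\
\gamma&=g-tA+t^2(\tfrac12g-a),&\Delta_\gamma\lambda&=-2mt\alpha-2qt^2\tau.
\end{aligned}$$
The conformal change formula reads
$$\operatorname{Ric}(g_t)=(\operatorname{Ric}_\gamma+\nabla^2_\gamma f)+p\nabla^2_\gamma\lambda+\beta\,d\lambda\otimes d\lambda-\big(\tfrac c2\Delta_\gamma\lambda+\beta|d\lambda|^2_\gamma\big)\gamma.$$
On substituting, the first-order term of $\operatorname{Ein}(g_t)$ cancels. The second-order term is
$$\mathcal R=-\tfrac p2a-\tfrac q2a'+\big(\tfrac12+\beta\big)(b-\tau g)+(1+\beta)b'-\tfrac m2e+\tfrac m2(1-c^2\alpha^2)g. \tag{16}$$
In particular, $\operatorname{tr}\mathcal R=-(\mu-n-1)\tau+mn(1-c^2\alpha^2)$.

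### 5.2 The action along the family

Put $s=\sinh t$ and $\Theta=s^2\operatorname{tr}(\Phi^{-1}BB^*)$. The $\gamma$-gradient of $\lambda$ is $sB$. So $|d\lambda|^2_\gamma=2\Theta$ and $\Delta_\gamma\lambda=-2ms\alpha-2q\Theta$.

The substitution $v=\Phi^{1/2}\hat v$ turns (14) into $C_1$ with $B$ replaced by $s\Phi^{-1/2}B$. Taking traces, and using the last line of (15), gives
$$\gamma^{ij}C_{ij}=(q-p)sB,\qquad\gamma^{ij}C^r_{il}C^l_{jr}=-k\Theta.$$
The $\gamma$-trace of (3) is therefore
$$\begin{aligned}
\operatorname{scal}_\gamma&=2mq\operatorname{tr}\Phi+\operatorname{div}(\gamma^{ij}C_{ij})+\gamma^{ij}C^r_{il}C^l_{jr}+q\Delta_\gamma\lambda\\
&=2mn\cosh t-2m(q-p)s\alpha-(k+2q^2)\Theta.
\end{aligned}$$

Define $\varphi_z(t)=\mathbb E\,e^{-z\lambda}$. The conformal change formula for total scalar curvature gives
$$S(g_t)=\mathbb E\big[e^{-p\lambda}\big(\operatorname{scal}_\gamma+2(2n-1)\beta\Theta\big)\big]-2mk\,\varphi_{p-c}.$$
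Integrating $\operatorname{div}(e^{-p\lambda}sB)$ gives $\mathbb E[e^{-p\lambda}(ms\alpha+p\Theta)]=0$. From $BB^*=1-A^2$ we get $s\,\partial_t\lambda=\Theta+s\alpha$. Hence $\mathbb E[e^{-p\lambda}\Theta]=-\frac mns\varphi_p'$, and
$$S(g_t)=2mn\cosh t\ \varphi_p+\tfrac mn(2n+kx)\sinh t\ \varphi_p'-2mk\,\varphi_{p-c}. \tag{17}$$

We evaluate $\varphi_z$ by characters. For a partition $\nu$, let $s_\nu$ be the Schur function, $H_\nu$ the product of the hook lengths, and $[z]_\nu=\prod_{(i,l)\in\nu}(z+l-i)$. Schur orthogonality gives
$$\int_{U(m)}s_\nu(UXU^*Y)\,dU=s_\nu(X)s_\nu(Y)/s_\nu(1).$$
Take $Y$ to be a projection of rank $p$. The Cauchy identity and the hook-content formula [M, Chapter I] then yield
$$\varphi_z=(\cosh t)^{-pz}\sum_\nu(-\tanh t)^{|\nu|}\,\frac{s_\nu(X)}{H_\nu}\,\frac{[z]_\nu[p]_\nu}{[m]_\nu},$$
where $\nu$ has at most $m$ rows.

The odd power sums of $X$ vanish and the even ones equal $m$. So odd $|\nu|$ contribute nothing, and the coefficients in degrees two and four are:

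| $\nu$ | $(2)$ | $(1^2)$ | $(4)$ | $(3,1)$ | $(2^2)$ | $(2,1^2)$ | $(1^4)$ |
|---|---|---|---|---|---|---|---|
| $s_\nu(X)/H_\nu$ | $\frac m4$ | $-\frac m4$ | $\frac{m(m+2)}{192}$ | $-\frac{m(m+2)}{64}$ | $\frac{m^2}{48}$ | $-\frac{m(m-2)}{64}$ | $\frac{m(m-2)}{192}$ |

Summing these terms, with $\zeta=z(m-z)$, gives
$$\varphi_z=1-\frac{n\zeta}{2(\mu-1)}t^2+\frac{n\zeta\,(n\zeta-2n-2\zeta+\frac23\mu-2)}{8(\mu-1)(\mu-9)}t^4+O(t^6).$$
We have $\zeta=n$ for $z=p$, and $\zeta=nx$ for $z=p-c$. Substituting in (17) and using $k^2x=(n+1)^2-\mu$, we obtain
$$[t^4]S(g_t)=-\frac{mnkx^2(n^2-3n+1)}{4(\mu-1)(\mu-9)}. \tag{18}$$

### 5.3 The second-order correction

Let $\Omega_+$ and $\Omega_-$ be the trace-free parts of $X\otimes X$ acting on $S^2\mathbb C^m$ and $\Lambda^2\mathbb C^m$. Their partial traces vanish, because $\operatorname{tr}X=0$ and $X^2=1$. So they lie in the irreducible modules $V_+$ and $V_-$ of highest weights $(2,0,\dots,0,-2)$ and $(1,1,0,\dots,0,-1,-1)$. We have
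$$\dim V_\pm=\tfrac14m^2(m\mp1)(m\pm3),\qquad|\Omega_\pm|^2=\frac{m^2(m\pm2)}{2(m\pm1)},$$
and the Casimir eigenvalues are $4(m\pm1)$.

Each tensor $Y$ in (16) thus splits orthogonally as $Y_0+Y_++Y_-$, with $Y_0$ invariant and $Y_\pm$ linear in $\Omega_\pm$. On a symmetric space $\Delta_L$ is the Casimir operator [K1]. So $L$ acts on the three parts by $-2m$, $2(m+2)$ and $2(m-2)$.

These eigenvalues are nonzero and distinct, so $y=L^{-1}\mathcal R$ is defined. The Bianchi identity $\operatorname{div}\bar{\mathcal R}=0$ holds for each part separately, so $\operatorname{div}\bar y=0$. By (2), $y$ satisfies the hypothesis of Lemma 1. Writing $\mathcal R^\circ$ for the trace-free part of $\mathcal R$,
$$(\bar{\mathcal R},y)=\frac{k(\operatorname{tr}\mathcal R_0)^2}{4mn}+\sum_\pm\frac{\|\mathcal R_\pm^\circ\|^2-\frac k{2n}\|\operatorname{tr}\mathcal R_\pm\|^2}{2(m\pm2)}. \tag{19}$$

Averaging over $M$ is the same as averaging over the conjugates of $X$ at a fixed point. By Schur orthogonality, the orthonormal coordinates of $\Omega_\pm$ are then uncorrelated, each with mean square
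$$\sigma_\pm=\frac{|\Omega_\pm|^2}{\dim V_\pm}=\frac{2(m\pm2)}{(\mu-1)(m\pm3)}.$$
The same argument in the adjoint module gives $\mathbb E\tau=mn/(\mu-1)$ and $\mathbb E\alpha^2=n/(\mu-1)$.

The partial traces of the operator $b$ are $BB^*$ and $B^*B$. Hence there is an orthogonal decomposition
$$b=b^{11}+b^{10}+b^{01}+\tfrac\tau ng,\qquad b^{10}=\tfrac1qa-\tfrac\tau ng,\qquad b^{01}=\tfrac1pa'-\tfrac\tau ng,$$
in which both partial traces of $b^{11}$ vanish.

**Lemma 4.** *We have $e_\pm=\pm b'_\pm$ and $(\alpha^2)_\pm=\mp\tau_\pm$. Moreover,*
$$\|b'_\pm\|^2=\tfrac12\sigma_\pm n\Pi_\pm,\qquad\|b^{11}_\pm\|^2=\tfrac12\sigma_\pm k^2x,$$
$$\|b^{10}_\pm\|^2=\frac{\sigma_\pm(p^2-1)(p\pm2)}{2(m\pm2)},\qquad\|\tau_\pm\|^2=\frac{\sigma_\pm n\Pi_\pm}{2(m\pm1)(m\pm2)}.$$
*The formula for $b^{01}$ is obtained by exchanging $p$ and $q$.*

*Proof.* Split the symmetric or exterior square of $\mathbb C^p\oplus\mathbb C^q$ into blocks $pp$, $pq$ and $qq$.

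The corner block of $\Omega_\pm$, from $qq$ to $pp$, represents the form $\frac12(b'\pm e)$. So this form equals $b'_\pm=\pm e_\pm$. The block has $n\Pi_\pm/4$ complex entries, and the trace conditions do not constrain them. The squared norm of the form is twice that of the block. This gives $\|b'_\pm\|^2$.

The middle diagonal block of $X\otimes X$ has entries $A_{il}D_{rs}\pm B_{is}\bar B_{lr}$. After a partial transposition it represents $j\pm b$, and its trace is $-\alpha^2\pm\tau$. Hence $(\alpha^2)_\pm=\mp\tau_\pm$, and $b_\pm$ is represented by $\pm\frac12$ times the middle block of $\Omega_\pm$. Each component of $b_\pm$ thus has half the squared norm of the corresponding component of that block.

It remains to find what fraction of the squared norm of each component of $V_\pm$ lies in the middle block.

- The component $\mathfrak{su}(p)\otimes\mathfrak{su}(q)$ has dimension $k^2x$. It is unconstrained, so the fraction is $1$.
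- A middle block $Y\otimes1$ with $\operatorname{tr}Y=0$ forces the $pp$ block $-\frac q{p\pm2}(Y\otimes1+1\otimes Y)$. The squared norms of these blocks are $q|Y|^2$ and $q^2|Y|^2/(p\pm2)$. So the fraction is $(p\pm2)/(m\pm2)$. For $p=2$ and the lower sign, the trace condition forces $Y=0$, in agreement with this formula.
- The middle block $1$ forces the scalar blocks $-q/(p\pm1)$ and $-p/(q\pm1)$. The fraction is $2\Pi_\pm/((m\pm1)(m\pm2))$.

Multiply each fraction by $\sigma_\pm/2$ and by the dimension of the component. For the scalar component, use $|\tau g/n|^2=2\tau^2/n$. ∎

By (16) and Lemma 4,
$$\mathcal R^\circ_\pm=\frac{n-kx}2\,b^{11}_\pm-\frac{kx}2\,(b^{10}_\pm+b^{01}_\pm)\mp\frac{\Pi_\mp(m\pm2)}{2k}\,b'_\pm,$$
$$\operatorname{tr}\mathcal R_\pm=\pm\big((m\pm1)\Pi_\mp-mnx\big)\tau_\pm,\qquad\operatorname{tr}\mathcal R_0=\frac{mn^2x}{\mu-1}.$$
The summands of $\mathcal R^\circ_\pm$ are pointwise orthogonal. So (19) becomes
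$$(\mu-1)(\bar{\mathcal R},y)=\frac{mn^3kx^2}{4(\mu-1)}+\frac18\sum_\pm\frac{\Gamma_\pm}{m\pm3}, \tag{20}$$
where
$$\Gamma_\pm=(n-kx)^2k^2x+\frac{k^2x^2U_\pm}{m\pm2}+nx\Pi_\mp(m\pm2)^2-\frac{2k\Pi_\pm\big((m\pm1)\Pi_\mp-mnx\big)^2}{(m\pm1)(m\pm2)},$$
$$U_\pm=(p^2-1)(p\pm2)+(q^2-1)(q\pm2)=m^3-(3n+1)m\pm2(\mu-2n-2).$$

Now combine (18) and (20) by Lemma 1. Expand the last square in $\Gamma_\pm$ using $\Pi_+\Pi_-=k^2x$. Then take partial fractions in $m$, holding $n$ and $x$ fixed. The poles at $m=\pm1$ cancel, leaving
$$\begin{aligned}
\frac{4(\mu-1)}{mx}F_4(h_X)={}&n^2+k^2x+\frac{2k^3(n+3)+2k^2x(5n-1)}{\mu-4}\\
&+\frac{n^2k^2+(n+4)(n-4k^3)-2kx(2n^2-12n+5)+k^4x^2}{\mu-9}.
\end{aligned}$$
With $x=1-c^2$ and $\mu=4n+k^2c^2$, this factors as
$$\boxed{F_4(h_X)=\frac{mn(n-1)^3(1-c^2)\big[3+2(n-4)c^2-(4n+1)c^4\big]}{2(m^2-1)(m^2-4)(m^2-9)}.}\tag{21}$$
The square bracket equals $(3-8c^2-c^4)+2nc^2(1-2c^2)$, which is positive because $c^2<\frac14$. Since $m\ge4$, we conclude that $F_4(h_X)>0$.

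## 6. Proofs of the theorems

Dimension two is classical, so assume $N\ge3$. Let $M$ be simply connected. By (I) and (II), either $\mathcal Q=0$ or $M$ appears in (1). In the second case, $F_4>0$ on $\mathcal Q\setminus\{0\}$ by:

- (6) for $E_6/F_4$;
- (11) for $SU(2n)/SO(2n)$ and $SU(2r)/Sp(r)$;
- (12) and (13) for $SU(2n)$;
- (21) for the Grassmannians.

So Lemma 2 applies in every case.

Let $g'$ be an Einstein metric near $g$, on $M$ or on a manifold isometrically covered by $M$. Rescale $g'$ so that its Einstein constant is $\Lambda$. By Ebin's slice theorem [B, Chapter 12], after a diffeomorphism $g'-g$ is small and divergence-free. The same holds for its lift to $M$, so Lemma 2(1) gives $g'=g$. Infinitesimal deformations and their formal extensions also lift to $M$, so Lemma 2(2) gives the statement about order three. This proves Theorem A.

For $E_6/F_4$ we have $\mathcal Q=\varepsilon(g)\ne0$, so Lemma 2(3) proves Theorem B. ∎
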